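\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Min}{\operatorname{Min}}
\def\ga{\gamma}
\def\Ga{\Gamma}
\def\al{\alpha}

\begin{document}

\title{Marked length spectrum rigidity for nonpositively curved graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a closed nonpositively curved graph manifold, of any dimension $n\geq 3$, is determined up to isometry by its marked length spectrum among all closed Riemannian manifolds without focal points.
\end{abstract}

\setcounter{section}{1}
\setcounter{subsection}{0}

\subsection{Introduction}

Let $N=M/\Ga$ and $N'=M'/\Ga$ be closed connected $C^\infty$ Riemannian manifolds whose fundamental groups have been identified with one group $\Ga$. For $g\in\Ga$ let $\ell(g)$ and $\ell'(g)$ be the least lengths of closed curves in the free homotopy class of $g$ in $N$ and in $N'$. The two manifolds have the same \emph{marked length spectrum} if $\ell=\ell'$.

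A nonpositively curved graph manifold of dimension $n$ is assembled, along flat totally geodesic hypersurfaces, from pieces that are locally the product of a surface and $\R^{n-2}$ (see section \ref{defs}). In dimension three every nonpositively curved metric on a graph manifold is of this form \cite{Sch}; for higher dimensions compare \cite{BuK,LS}. Our result is:

\begin{theorem}\label{main}
Let $N$ be a nonpositively curved graph manifold of dimension $n\geq3$, and let $N'$ be a closed Riemannian manifold without focal points. If $N$ and $N'$ have the same marked length spectrum, then there is a $\Ga$-equivariant isometry $M\to M'$. In particular $N$ and $N'$ are isometric.
\end{theorem}

\begin{corollary}\label{conj}
If the geodesic flow of a closed manifold without focal points is $C^0$ conjugate to that of a nonpositively curved graph manifold, then the two manifolds are isometric.
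\end{corollary}

The closest earlier result is due to Croke \cite{Cr2}, who proved the corollary when both manifolds are three dimensional nonpositively curved graph manifolds. Theorem \ref{main} needs only the lengths of closed geodesics in place of a conjugacy, holds in every dimension, and allows $N'$ to have some positive curvature.

Burns and Katok \cite{BK} asked whether the marked length spectrum determines a negatively curved metric. For surfaces this was proved by Otal \cite{O} and Croke \cite{Cr1}. It was extended to a nonpositively curved metric compared with one without conjugate points in \cite{CFF}, and to Anosov metrics in \cite{GLP}. In higher dimensions it is known when one of the metrics is locally symmetric \cite{H,BCG}, and for nearby metrics of nonpositive curvature with Anosov geodesic flow \cite{GL}. Conjugacy rigidity is known in nonpositive curvature and higher rank \cite{CEK}. There are also coarse results, whose conclusion is a rough isometry \cite{NW,WXY}. Graph manifolds are neither Anosov nor locally symmetric, and in dimension three they have rank one.

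One would like to assume only that $N'$ has no conjugate points, as in \cite{CFF} (see also \cite{BM}). We have not been able to prove this. Our argument uses the flat torus theorem in $N'$, and by an example of Kleiner that theorem can fail for metrics without conjugate points (see \cite{D}).

As in \cite{Cr2}, we first show that the pieces are isometric and then that they are glued in the same way. The idea of studying geodesics that are nearly tangent to the Euclidean factor comes from \cite{CK1,Cr2}. There it is combined with the uniform continuity of the conjugacy, which we do not have. The closed geodesics lying in a single piece give only the ``geometric data'' of \cite{CK2}, and these do not determine the metric.

In section \ref{blocks} we use instead closed geodesics that wind $i$ times around the fibre of a piece and make excursions into the neighboring pieces. For suitable excursions, the term of order $1/i$ in their length gives the length of a closed geodesic in the \emph{double} of the base surface. We can then apply \cite{CFF} to the doubles. Section \ref{gluing} treats the gluing. It starts from Croke's idea of detecting a vertical shift by winding around the fibre, and adds an argument that is needed when the fibres of adjacent pieces intersect.

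\subsection{Notation and preliminaries}\label{defs}

A manifold has no focal points if every nonzero Jacobi field $J$ with $J(0)=0$ satisfies $(|J|^2)'>0$ for $t>0$. Nonpositive curvature implies this. For the universal cover $M$ of a closed manifold $M/\Ga$ without focal points we use the following facts; see \cite{OS,Es} and the summary in \cite[\S3.2]{D}.

\begin{itemize}
\item[(F1)] Geodesics between points are unique. Every axis of $g\in\Ga$ is translated by $\ell(g)=\min_x d(x,gx)$. The normal exponential map of a complete totally geodesic hypersurface is a diffeomorphism.
\item[(F2)] The Busemann function $b(x)=\lim_{t\to\infty}(d(x,c(t))-t)$ of a ray $c$ is $C^2$ and convex. Hence the flow $\Phi_t$ of $-\nabla b$ does not increase lengths for $t\geq0$, and its forward flow lines are exactly the rays at bounded distance from $c$.
\item[(F3)] Two distinct complete geodesics at bounded distance bound a flat strip.
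\item[(F4)] If $A\subset\Ga$ is free abelian of rank $r$, the set $\Min(A)$ of points minimally displaced by every element of $A$ is nonempty, closed and convex. It splits as $D\times\R^r$, with $A$ acting trivially on $D$ and as a lattice of translations on $\R^r$. The normalizer of $A$ preserves this splitting and the centralizer acts cocompactly on $\Min(A)$.
\end{itemize}

If the displacement of $g$ attains a minimum on a closed convex $g$-invariant set, then that set contains an axis. So $\ell(g)$ can be computed there.

\begin{lemma}\label{rays}
If $r_1,r_2$ are unit speed rays in $M$ with $d(r_1(t),r_2(t))\to0$, then $d(r_1(0),r_2(T))=T+o(1/T)$.
\end{lemma}

\begin{proof}
Let $b$ be the Busemann function of $r_1$. Then $b(r_1(t))=b(r_2(t))=-t$, which gives the lower bound. Fix $t_0$ and let $\sigma:[0,1]\to M$ be the geodesic from $r_1(t_0)$ to $r_2(t_0)$, of length $\delta$. The curve
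$$s\mapsto\Phi_{\tau(s)}(\sigma(s)),\qquad \tau(s)=b(\sigma(s))+t_0+\delta+sT\geq0,$$
joins $r_1(t_0+\delta)$ to $r_2(t_0+\delta+T)$. Its velocity has component $T$ along $-\nabla b$, and by (F2) the orthogonal component has norm at most $\delta$. Thus
$$d(r_1(0),r_2(t_0+\delta+T))\leq t_0+\delta+T+\frac{\delta^2}{2T}.$$
The lemma follows since $\delta\to0$ as $t_0\to\infty$.
\end{proof}

We write $\ell_Y(g)$ for the infimum of the displacement of an isometry $g$ of a space $Y$. We use the same letter for a Euclidean space and its vector space of translations.

\begin{lemma}\label{euclid}
Let a group $H$ act by product isometries on $Y\times E$ and $Y'\times E'$, with $E,E'$ Euclidean, and with equal translation lengths. Suppose a normal subgroup $A\cong\Z^r$ acts trivially on $Y,Y'$ and as a lattice of translations on $E,E'$. Then there is an $H$-equivariant isometry $E\to E'$, and $\ell_Y=\ell_{Y'}$ on the centralizer $Z$ of $A$.
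\end{lemma}

\begin{proof}
Identify both spaces of translations with $A\otimes\R$. The inner products agree because they agree on $A$. The subgroup $Z$ has finite index and acts by translations $\varphi(g)$ and $\varphi'(g)$. For $g\in Z$ and $a\in A$ the squared translation length of $ga$ is
$$\ell_Y(g)^2+|\varphi(g)+a|^2=\ell_{Y'}(g)^2+|\varphi'(g)+a|^2 .$$
Varying $a$ gives $\varphi=\varphi'$ and $\ell_Y=\ell_{Y'}$. Now $H$ acts on the affine space of isometries $E\to E'$ whose linear part is the identity of $A\otimes\R$, and $Z$ acts trivially. The barycenter of an orbit is a fixed point.
\end{proof}

Let $N=M/\Ga$ be closed, nonpositively curved and of dimension $n\geq3$. Suppose it contains a nonempty finite family of disjoint closed flat totally geodesic hypersurfaces. Their lifts to $M$ are the \emph{walls} $F_e$. They cut $M$ into closed convex \emph{blocks} $B_v$, and we index walls and blocks by the edges and vertices of the dual tree $\mathcal T$. We call $N$ a \emph{nonpositively curved graph manifold} if the family can be chosen so that:

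\begin{itemize}
\item[(i)] $B_v$ is isometric to $X_v\times E_v$, where $E_v\cong\R^{n-2}$ and $X_v$ is a surface bounded by at least three complete geodesics;
\item[(ii)] if $B_v$ and $B_w$ meet along $F_e$, then $E_v$ and $E_w$ are not parallel in $F_e$.
\end{itemize}

We recall the standard group theory of this situation (compare \cite{Sch,LS}). The stabilizer $\Ga_v$ acts cocompactly on $B_v$, and it preserves the splitting because $X_v$ is not flat. It acts discretely on $X_v$. Indeed, a nontrivial isometry close to the identity would translate along two boundary lines and make $X_v$ a flat strip. By Bieberbach's theorem, the elements that act trivially on $X_v$ and by translations on $E_v$ form a lattice $A_v$ in $E_v$, normal in $\Ga_v$. The group $\Ga_v/A_v$ is virtually free and nonelementary. So $X_v$ is Gromov hyperbolic, and distinct boundary lines have no common endpoint at infinity.

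Let $Z_v$ be the centralizer of $A_v$ in $\Ga_v$. It has finite index and acts on $E_v$ by translations $\varphi_v(g)$. Let $\Lambda_e\cong\Z^{n-1}$ be the group of elements of $\Ga$ that translate $F_e$ and preserve its sides. If $v$ is an endpoint of $e$ then $A_v\subset\Lambda_e\subset Z_v$.

The next lemma is well known when $N'$ has nonpositive curvature \cite{Sch,LS}. Related splitting results without focal points are in \cite{D}.

\begin{lemma}\label{structure}
Let $N'=M'/\Ga$ be closed and without focal points. The sets $\Min(\Lambda_e)\subset M'$ are pairwise disjoint flat slabs of finite, possibly zero, width. Their middle hyperplanes $F'_e$ cut $M'$ into blocks $B'_v=X'_v\times E'_v$ satisfying (i) and (ii), with the same dual $\Ga$-tree $\mathcal T$. The group $A_v$ acts trivially on $X'_v$ and as a lattice of translations on $E'_v$.
\end{lemma}

\begin{proof}
Both manifolds are aspherical, so $\dim N'=n$. In $M$ the slab $\Min(\Lambda_e)$ has finite width, since no block is flat. Hence $\Lambda_e$ has finite index in its centralizer. By (F4), $\Min(\Lambda_e)\subset M'$ is then also a slab of finite width.

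Let $q:M\to M'$ be continuous and equivariant. It is a quasi-isometry, and $q(F_e)$ is at finite Hausdorff distance from $F'_e$. By (F1) the complement of any tubular neighborhood of $F_e$ or $F'_e$ has two components, each containing points arbitrarily far from the wall. So $q$ takes the two sides of $F_e$ to within finite Hausdorff distance of the two sides of $F'_e$. Thus for $f\neq e$ the slab of $f$ lies in a bounded neighborhood of one side of $F'_e$, but not in a bounded neighborhood of $F'_e$ itself.

Suppose one of the parallel hyperplanes of that slab met a hyperplane $F$ of the slab of $e$. They would cross, and we would get a ray $c$ that leaves $F$ transversally and stays within some distance $R$ of $F$. Take $p_t\in F$ with $d(p_t,c(t))\leq R$. The Busemann function $b$ of $c$ satisfies $b(p_t)\leq R-t$. Since $b$ is convex, the initial directions of the segments from $c(0)$ to $p_t$ converge to $c'(0)$. This is impossible, because these segments lie in $F$.

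So the slabs are disjoint, and the $F'_e$ separate one another exactly as the $F_e$ do. They form a locally finite family, and their dual tree is $\mathcal T$.

The closed convex set $C=B'_v\cap\Min(A_v)$ contains $\partial B'_v$. Suppose $y\in B'_v\setminus C$, let $x\in C$ be nearest to $y$, and let $c$ be the ray from $x$ through $y$. This ray never returns to $C$, so it stays in $B'_v$. Its Busemann function is convex and has nonnegative derivative at $x$ in the directions of $C$. It is therefore nonnegative on $C$, and $d(c(t),C)\geq t$. But every point of $B'_v$ is within a bounded distance of $\partial B'_v$, since $N'$ is compact. Hence $B'_v\subset\Min(A_v)$.

Being convex and $A_v$-invariant, $B'_v$ is a union of Euclidean fibres of $\Min(A_v)$. This gives (i). Condition (ii) holds because $A_v$ and $A_w$ span different hyperplanes of $\Lambda_e\otimes\R$.
\end{proof}

We apply the lemma to $M$ as well, and take every wall to be the middle of its slab. Let $P_v$ be the union of $B_v$ and the slabs around its walls. Let $C_v$ be the closure of what is left of $B_v$ when these slabs are removed. Then
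$$P_v=\hat X_v\times E_v,\qquad C_v=Y_v\times E_v,\qquad Y_v\subset X_v\subset\hat X_v,$$
and the three surfaces differ by flat strips along the boundary. For adjacent $v,w$ the set $P_v\cap C_w$ is a flat hyperplane. By (F3) and the maximality of the slabs,
\begin{equation}\label{nostrip}
\text{no boundary line of $Y_w$ is parallel to another geodesic of $Y_w$.}
\end{equation}
Primes denote the corresponding objects in $M'$.

\subsection{The marked length spectrum and the blocks}\label{blocks}

From now on $\ell=\ell'$. By Lemma \ref{euclid} and its proof, we may identify the Euclidean vector spaces $E_v$ and $E'_v$. Then $\varphi_v=\varphi'_v$, and each element of $Z_v$ has the same translation length on $Y_v,X_v,\hat X_v$ and on their primed versions. Similarly, the translations of $F_e$ and of $F'_e$ form the same Euclidean vector space $\Lambda_e\otimes\R$. Until Proposition \ref{isom} we use only the absence of focal points, so $M$ and $M'$ play symmetric roles.

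We first describe an excursion into a neighboring block. Let $e$ join $v$ to $w$, put $Y=Y_w$, and write $F=P_v\cap C_w=m\times E_w$, where $m$ is a boundary line of $Y$. Choose a unit vector $\nu\in\Lambda_e\otimes\R$ orthogonal to $E_w$, and parametrize $m$ by arclength in the direction $\nu$. For $\al\in Z_w$ with $\al m\neq m$ set
$$\kappa(\al)=\inf_{t,t^*}\big[d(m(t),\al m(t^*))-(t^*-t)\big],\qquad
\theta(\al)=\kappa(\al)\nu+\varphi_w(\al).$$
The infimum is the monotone limit as $t\to-\infty$ and $t^*\to+\infty$. It is finite because $m$ and $\al m$ have no common endpoint. For $\lambda\in\Lambda_e$ we have
$$\theta(\al\lambda)=\theta(\lambda\al)=\theta(\al)+\lambda.$$
Call $\al$ \emph{admissible} if $\kappa(\al)+\kappa(\al^{-1})\geq0$. This property is unchanged when $\al$ is multiplied on either side by an element of $\Lambda_e$.

\begin{lemma}\label{excursion}
\begin{itemize}
\item[(a)] $\kappa(\al)$ and $\theta(\al)$ are the same in $M$ and $M'$.
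\item[(b)] If $\al$ is admissible, then $d(y,\al y^*)\geq|y^*+\theta(\al)-y|$ for all $y,y^*\in F$.
\item[(c)] As $t,t^*\to+\infty$,
$$d(m(-t),\al m(t^*))=t+t^*+\kappa(\al)+o(1/t)+o(1/t^*).$$
\item[(d)] For every $\delta>0$ there is an admissible $\al$ with $|\theta(\al)|<\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\beta\in\Lambda_e$ that translates $m$ by $\mu>0$. By hyperbolicity and \eqref{nostrip}, geodesics of $Y$ whose endpoints tend to $m(-\infty)$ and $m(+\infty)$ converge to $m$. In particular they pass within $o(1)$ of $m(0)$.

(a) As $j\to\infty$, the fixed points at infinity of $\beta^j\al\beta^j$ tend to $m(\pm\infty)$. So its axis passes within $o(1)$ of $m(0)$, and
$$\ell_Y(\beta^j\al\beta^j)=d(m(-j\mu),\al m(j\mu))+o(1)=2j\mu+\kappa(\al)+o(1).$$
The same holds in $Y'$. Since $\ell_Y=\ell_{Y'}$ and $\varphi_w=\varphi'_w$, (a) follows.

(b) The distance $d(m(t),\al m(t^*))$ is at least $t^*-t+\kappa(\al)$. It is also at least $t-t^*+\kappa(\al^{-1})\geq-(t^*-t+\kappa(\al))$. Now use the product structure of $C_w$.

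(c) Let $c$ be a geodesic of $Y$ from $m(-\infty)$ to $\al m(+\infty)$. Then $d(c(t),m)\to0$ as $t\to-\infty$; otherwise translates of $c$ by powers of $\beta$ would subconverge to a geodesic contradicting \eqref{nostrip}. Comparing Busemann functions, we get $d(c(t),m(t+a_-))\to0$ for some constant $a_-$. Likewise $d(c(t),\al m(t+a_+))\to0$ as $t\to+\infty$ for some $a_+$. Hence $\kappa(\al)=a_--a_+$. Lemma \ref{rays}, applied at both ends with starting point $c(0)$, gives the upper bound in (c). The lower bound is the definition of $\kappa$.

(d) Suppose neither $\al_1$ nor $\al_2$ preserves $m$, and let $\al=\al_1\beta^{2j}\al_2$. For large $j$ it does not preserve $m$. As $j\to\infty$, the lines $\beta^{-j}\al_1^{-1}m$ and $\beta^j\al_2m$ tend uniformly to the points $m(-\infty)$ and $m(+\infty)$. Every segment joining them therefore passes within $o(1)$ of $m(0)$. So, uniformly in $t$ and $t^*$,
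$$d(m(t),\al m(t^*))=d(m(t),\al_1m(j\mu))+d(m(-j\mu),\al_2m(t^*))+o(1).$$
Letting $t\to-\infty$ and $t^*\to+\infty$ gives
$$\kappa(\al)=2j\mu+\kappa(\al_1)+\kappa(\al_2)+o(1).$$
Letting $t\to+\infty$ and $t^*\to-\infty$ gives $\kappa(\al^{-1})\geq2j\mu-O(1)$. Thus $\al$ is admissible for large $j$, and
$$\theta(\al)=\theta(\al_1)+\theta(\al_2)+o(1)\pmod{\Lambda_e}.$$

It follows that the closure of the set of values of $\theta$ in the torus $(\Lambda_e\otimes\R)/\Lambda_e$ is a nonempty closed subsemigroup. Such a subsemigroup contains $0$. Take $\al_1=\al_2$ with $\theta(\al_1)$ close to $\Lambda_e$, take $j$ large, and multiply $\al$ by a suitable element of $\Lambda_e$.
\end{proof}

Now fix $v$ and write $X=\hat X_v$, $E=E_v$ and $P=X\times E$. A \emph{chain} consists of an element $g\in Z_v$ and boundary lines $l_1,\dots,l_{k+1}$ of $X$ with $l_{j+1}\neq l_j$ and $l_{k+1}=gl_1$. Its length is
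$$L=\inf\Big\{\sum_{j=1}^k d(x_j,x_{j+1})\ :\ x_j\in l_j,\ x_{k+1}=gx_1\Big\}.$$
The boundary lines of $X$ and of $X'$ are both indexed by the edges at $v$. So the chain also has a length $L'$ in $X'$.

\begin{proposition}\label{chains}
$L=L'$ for every chain.
\end{proposition}

\begin{proof}
By symmetry it suffices to prove $L'\leq L$. Let $F_j=l_j\times E$, and let $w_j$ be the neighbor of $v$ across $F_j$. By (ii) there is $\ga\in A_v$ whose translation vector $V$ lies in none of $E_{w_1},\dots,E_{w_k}$. Write $F_j=m_j\times E_{w_j}$, and choose the direction $\nu_j$ of $m_j$ so that $\langle V,\nu_j\rangle>0$.

Fix $\delta>0$ and admissible elements $\al_j\in Z_{w_j}$ such that $\theta_j=\theta(\al_j)$ has norm less than $\delta$. For integers $i,n_1,\dots,n_k$ put
$$a_j=\ga^{n_j}\al_j\ga^{-n_j},\qquad h=a_1a_2\cdots a_k\,\ga^ig.$$
Each $a_j$ is admissible, with $\theta(a_j)=\theta_j$. Consecutive hyperplanes in the list
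$$F_1,\ a_1F_1,\ a_1F_2,\ a_1a_2F_2,\ a_1a_2F_3,\ \dots,\ a_1\cdots a_kF_{k+1}=hF_1$$
are distinct, and they bound alternately a translate of some $C_{w_j}$ and a translate of $P$. The corresponding path in $\mathcal T$ extends to the axis of $h$. So an axis of $h$ in $M$ crosses these hyperplanes in order, and
\begin{equation}\label{length}
\ell(h)=\inf\sum_{j=1}^k\big[d(y_j,a_jy_j^*)+d(y_j^*,y_{j+1})\big].
\end{equation}
Here the infimum is over $y_j,y_j^*\in F_j$, with $y_{k+1}=\ga^igy_1$. The same formula holds in $M'$.

Put $y^*_{k+1}=\ga^igy_1^*$ and $\theta_{k+1}=g_*\theta_1$, and consider the $k$ segments in $P$ from $y_j^*$ to $y_{j+1}^*+\theta_{j+1}$. Their $E$-components add up to $iV+U$, where
$$U=\varphi_v(g)+\sum_{j=1}^k\mathrm{pr}_E\,\theta_j .$$
By Lemma \ref{excursion}(a), the vector $U$ is the same in $M$ and $M'$.

\medskip\noindent\emph{Lower bound in $M'$.} By Lemma \ref{excursion}(b) and the triangle inequality, the sum in \eqref{length} is at least the total length of the $k$ segments. Their projections to $X'$ have total length at least $L'_\delta:=\max(L'-k\delta,0)$. Hence, for every choice of the $n_j$,
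\begin{equation}\label{lower}
\ell'(h)\geq\sqrt{(L'_\delta)^2+|iV+U|^2}.
\end{equation}

\medskip\noindent\emph{Upper bound in $M$.} Choose points $x_j\in l_j$ whose sum in the definition of $L$ is at most $L+\delta$. We will take $y_j^*$ over $x_j$. The projection to $X$ of the $j$th segment then has a fixed length $D_j>0$, and
$$D:=\sum_j D_j\leq L+(k+1)\delta.$$
Fix $0<\epsilon<1/2k$, let $T=\epsilon i$, and put
$$y_j=y_j^*+\theta_j-2TV.$$
Choose the $E$-coordinates of the $y_j^*$ so that the segment from $y_j^*$ to $y_{j+1}$ has $E$-component $(D_j/D)((i-2kT)V+U)$. This is possible because these vectors have the required sum. Then
$$\sum_jd(y_j^*,y_{j+1})=\sqrt{D^2+|(i-2kT)V+U|^2}.$$

Next choose $n_j$ so that the $m_j$-coordinate of $\ga^{-n_j}y_j^*$ is $T\langle V,\nu_j\rangle+O(1)$. The $m_j$-coordinate of $\ga^{-n_j}y_j$ is then $-T\langle V,\nu_j\rangle+O(1)$. Since $y_j^*+\theta_j-y_j=2TV$, Lemma \ref{excursion}(c) gives
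$$d(y_j,a_jy_j^*)=d(\ga^{-n_j}y_j,\al_j\ga^{-n_j}y_j^*)=2T|V|+o(1/i).$$
Thus, as $i\to\infty$,
\begin{equation}\label{upper}
\ell(h)\leq2k\epsilon i|V|+\sqrt{D^2+|(1-2k\epsilon)iV+U|^2}+o(1/i).
\end{equation}

Let $U^\perp$ be the part of $U$ orthogonal to $V$. Subtract $i|V|+\langle U,V\rangle/|V|$ from \eqref{lower} and \eqref{upper}, multiply by $2i|V|$, and let $i\to\infty$. Since $\ell(h)=\ell'(h)$, we obtain
$$(L'_\delta)^2+|U^\perp|^2\leq\frac{D^2+|U^\perp|^2}{1-2k\epsilon}.$$
Letting $\epsilon\to0$ gives $L'_\delta\leq D$. Letting $\delta\to0$ gives $L'\leq L$.
\end{proof}

Choose a subgroup of finite index in $Z_v$ that contains $A_v$ and whose quotient $G$ by $A_v$ is free and preserves the orientation of $X$. Then $G$ acts freely on $X$ and $X'$. Let $S$ and $S'$ be the doubles of $X/G$ and $X'/G$ along their boundaries.

\begin{lemma}\label{double}
The metrics on $S$ and $S'$ are $C^\infty$ and have no conjugate points.
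\end{lemma}

\begin{proof}
The argument is the same for both, and we omit primes. Let $F=l\times E=m\times E_w$ be a boundary hyperplane of $P$. Let $s$ and $t$ be the affine coordinates on $F$ given by $l$ and $m$. In Fermi coordinates $(r,y)$ along $F$ the metric of $M$ is
$$dr^2+|dy|^2+f_1(r,s)\,ds^2\quad(r\geq0),\qquad dr^2+|dy|^2+f_2(r,t)\,dt^2\quad(r\leq0),$$
with $f_1=f_2=0$ at $r=0$. By (ii), $ds^2$ and $dt^2$ are linearly independent. Since the metric is smooth, $f_1$ vanishes to infinite order at $r=0$. So the double is smooth.

Let $c$ be a geodesic of $X$ that starts transversally from $l$. Let $\psi$ be the solution of the scalar Jacobi equation along $c$ with $\psi(0)=1$ and $\psi'(0)=0$. We claim that $\psi$ is nondecreasing as long as $c$ is defined.

For $z\in E$, extend $c\times\{z\}$ backward into $C_w$ and project to $Y_w$. We get a geodesic leaving $m$ at an angle independent of $z$. By (ii), its initial point ranges over all of $m$ as $z$ varies. The initial points for which it exits through a given boundary line of $Y_w$ form an open set. If all these geodesics exited, then by connectedness they would exit through the same line. That line would be invariant under $\Lambda_e$, which is impossible. So we can choose $z$ such that the backward ray stays in $C_w$.

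Translate this ray by multiples of a vector $u\in E_w\setminus E$, and extend the translates to complete geodesics. They are backward asymptotic to one another. By (F2) the resulting Jacobi field $J$ has nondecreasing norm. Also $J(0)=u$ and $J'(0)=0$. Inside $P$, the components of $J$ along $E$ and along $c'$ are constant. Its remaining component is a nonzero constant times $\psi$, because $u\notin E$ and $c$ is transversal to $l$. The claim follows.

Now let $\chi$ be a scalar Jacobi field along a geodesic of $S$, with $\chi(0)=0$ and $\chi'(0)>0$. If the geodesic runs along the common boundary of the two halves, the curvature along it vanishes. Otherwise $\chi>0$ and $\chi'>0$ up to and including the next crossing of that boundary, because $M$ has no focal points.

Suppose $\chi>0$ and $\chi'\geq0$ at some crossing. Until the following crossing, $\chi$ is a positive multiple of $\psi$ plus a nonnegative multiple of the increasing solution that vanishes at the crossing. So both inequalities persist. By induction, $\chi$ never vanishes again.
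\end{proof}

We use the following theorem of Croke, Fathi and Feldman \cite[Theorem A]{CFF}. \emph{Suppose two metrics on a closed surface of genus at least two have the same marked length spectrum, one has nonpositive curvature, and the other has no conjugate points. Then they are isometric by a map homotopic to the identity.}

\begin{proposition}\label{isom}
For every $v$ there is a $\Ga_v$-equivariant isometry $I_v:B_v\to B'_v$ that preserves the splittings and takes each boundary wall $F_e$ to $F'_e$.
\end{proposition}

\begin{proof}
Choose a continuous $G$-equivariant map $X\to X'$ that takes each boundary line to the corresponding one. Its double $S\to S'$ is an isomorphism on fundamental groups, and so is homotopic to a diffeomorphism.

This marking preserves the marked length spectrum. Suppose first that a free homotopy class is represented in one half of $S$, by $g\in G$. Folding $S$ onto that half shows that its minimal length is $\ell_X(g)=\ell_{X'}(g)$. For any other class, a lift to the universal cover must cross a periodic sequence of lifts of the boundary curves. Folding turns this sequence into a chain, and the minimal length of the class is the length of that chain. The corresponding class in $S'$ gives the same chain, so Proposition \ref{chains} applies.

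By Lemma \ref{double} and \cite{CFF}, the marking is homotopic to an isometry. By reflection symmetry, each boundary curve of $X/G$ is the middle curve of the maximal flat cylinder in its homotopy class in $S$ (the cylinder may have width zero). The same is true in $S'$. So the isometry matches the boundary curves. It lifts to a $G$-equivariant isometry $K:X\to X'$ that takes each boundary line to the corresponding one.

Only one isometry matches the boundary lines in this way. To see this, consider an isometry of $X$ that preserves every boundary line. For any two boundary lines $l\neq l_1$, it preserves the compact set of points of $l$ nearest to $l_1$. These sets occur arbitrarily far along $l$. So the isometry fixes $l$ pointwise and is the identity.

It follows that $K$ is $\Ga_v$-equivariant. It preserves the maximal flat strips along the boundary and their middle lines, so it takes $X_v$ to $X'_v$. Let $I_v$ be its product with the equivariant isometry $E_v\to E'_v$ of Lemma \ref{euclid}.
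\end{proof}

\subsection{Gluing the blocks}\label{gluing}

Choose $I_v$ for one vertex in each $\Ga$-orbit, and put $I_{gv}=gI_vg^{-1}$. Let $e$ be an oriented edge from $v$ to $w$. The restrictions of $I_v$ and $I_w$ to $F_e$ both commute with $\Lambda_e$. So there is a vector $\omega_e\in\Lambda_e\otimes\R$ with
$$I_w(y)=I_v(y+\omega_e)\qquad(y\in F_e).$$
We have $\omega_{-e}=-\omega_e$ and $\omega_{ge}=g_*\omega_e$. Given vectors $\tau_v\in E_v$, the maps $y\mapsto I_v(y+\tau_v)$ agree on $F_e$ exactly when
\begin{equation}\label{match}
\tau_v-\tau_w=\omega_e .
\end{equation}

\begin{lemma}\label{segment}
The equations \eqref{match} can be solved along every embedded segment of $\mathcal T$.
\end{lemma}

\begin{proof}
Take an element of $\Ga$ that fixes the first vertex of the segment and moves its first edge. Take another that fixes the last vertex and moves the last edge. Their product $h$ has an axis in $\mathcal T$ containing the segment. Let $v_j$, $j\in\Z$, be the vertices of this axis, with $v_{j+k}=hv_j$. Let $e_j$ be the edge from $v_j$ to $v_{j+1}$. All sequences indexed by $j$ below are taken to be $h$-periodic in the same sense.

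For $z=(z_1,\dots,z_k)\in\bigoplus_{j=1}^kE_{v_j}$ define
$$\mathcal L(z)=\inf\Big\{\sum_{j=1}^kd(y_{j-1},y_j+z_j)\ :\ y_j\in F_{e_j},\ y_k=hy_0\Big\}.$$
This function is Lipschitz. It is convex because $M$ has nonpositive curvature. For $a$ in the lattice $\bigoplus A_{v_j}$, the argument for \eqref{length} gives
$$\ell(a_1\cdots a_kh)=\mathcal L(a).$$

By (ii) we can write $\omega_{e_j}=p_j-q_j$ with $p_j\in E_{v_j}$ and $q_j\in E_{v_{j+1}}$. Parametrize $F'_{e_j}$ by
$$y\mapsto I_{v_j}(y+p_j)=I_{v_{j+1}}(y+q_j).$$
The same computation in $M'$ then gives
$$\ell'(a_1\cdots a_kh)=\mathcal L(a+s),\qquad s_j=p_j-q_{j-1}\in E_{v_j}.$$
Hence $\mathcal L(a+s)=\mathcal L(a)$ for every lattice point $a$.

There is a sequence of integers $i\to\infty$ along which the distance from $is$ to the lattice tends to $0$. Along this sequence $\mathcal L((i+1)s)-\mathcal L(is)\to0$. By convexity these increments are nondecreasing in $i$, so none is positive. Thus $\mathcal L(is)\leq\mathcal L(0)$ for all $i\geq0$.

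For each $i$ choose points $y_j$ that realize $\mathcal L(is)$ to within $1$. The projections of $y_{j-1}$ and $y_j$ to $X_{v_j}$ lie on distinct boundary lines and are a bounded distance apart. So they remain in a compact set as $i\to\infty$. Therefore $y_j$ is within a bounded distance of $o_j+u_j$, where $o_j\in F_{e_j}$ is fixed and $u_j\in E_{v_j}\cap E_{v_{j+1}}$ depends on $i$. The $E_{v_j}$-components then give
$$is_j+u_j-u_{j-1}=O(1).$$

Divide by $i$ and recall that the image of a linear map between finite dimensional spaces is closed. We find an $h$-periodic sequence $u_j\in E_{v_j}\cap E_{v_{j+1}}$ with $s_j=u_{j-1}-u_j$. The vectors
$$\tau_{v_j}=p_j+u_j=q_{j-1}+u_{j-1}\in E_{v_j}$$
satisfy $\tau_{v_j}-\tau_{v_{j+1}}=p_j-q_j=\omega_{e_j}$.
\end{proof}

\begin{lemma}\label{tree}
The equations \eqref{match} can be solved on all of $\mathcal T$.
\end{lemma}

\begin{proof}
Let $v_0,\dots,v_r$ be a walk in $\mathcal T$, possibly with backtracking. By a solution along the walk we mean a sequence $\tau_j\in E_{v_j}$ that satisfies \eqref{match} at each step. We show by induction on the number of backtracks that a solution exists. If there are none, this is Lemma \ref{segment}.

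Suppose $v_{j-1}=v_{j+1}$. Choose $\al\in Z_{v_j}$ with $\al v_{j+1}\neq v_{j+1}$, and apply $\al$ to the part of the walk after $v_j$. The new walk has one backtrack fewer, so it has a solution. Apply $\al_*^{-1}$ to the terms of that solution after $\tau_j$. Since $\al_*$ is the identity on $E_{v_j}$, the result is a solution along the original walk.

At a backtrack any solution has $\tau_{j-1}=\tau_{j+1}$. As $\mathcal T$ is a tree, a solution therefore takes the same value at all visits to a vertex. Every finite subtree is the image of a walk, so \eqref{match} can be solved on every finite subtree.

Fix a vertex $v_0$. A solution on a subtree containing $v_0$ is determined by $\tau_{v_0}$, and the possible values of $\tau_{v_0}$ form a nonempty affine subspace of $E_{v_0}$. These subspaces decrease along an exhaustion of $\mathcal T$ by finite subtrees, so they stabilize. Any point of their intersection gives a solution on $\mathcal T$.
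\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau$ be given by Lemma \ref{tree}. The maps $y\mapsto I_v(y+\tau_v)$ fit together to a distance preserving bijection $I:M\to M'$, which is a Riemannian isometry. It remains to arrange equivariance.

For $g\in\Ga$, the map $g^{-1}Ig$ is built in the same way from another solution of \eqref{match}. It therefore differs from $I$ by a translation along $E_v$ in each block $B_v$. The translation vectors agree across the walls, so they form a parallel vector field on $M$.

If $n=3$, then $E_v\cap E_w=0$ for adjacent vertices. The parallel field vanishes and $I$ is equivariant.

In general, write $M=M_0\times W$, where $W$ is the Euclidean de Rham factor. Use $I$ to transport the action of $\Ga$ on $M'$ to a second action on $M$. For each $g$ the two actions differ by a translation of $W$, so they agree on $M_0$. By Eberlein \cite{Eb}, the elements of $\Ga$ that in the first action are translations of $W$ and are trivial on $M_0$ form a normal subgroup, which is a lattice in $W$. In the second action this subgroup again acts by translations of $W$. It does so freely and properly, and hence as a lattice.

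Lemma \ref{euclid} now gives an isometry of $W$ that intertwines the two actions on $W$. Its product with the identity of $M_0$, followed by $I$, is a $\Ga$-equivariant isometry $M\to M'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{conj}]
A conjugacy is a homeomorphism of unit tangent bundles that commutes with the flows. Since $n\geq3$, it induces an isomorphism $\pi_1(N)\to\pi_1(N')$. It takes each closed geodesic to a closed geodesic of the same length in the corresponding class. By (F1), closed geodesics in either manifold minimize length in their classes. So $\ell=\ell'$, and Theorem \ref{main} applies.
\end{proof}

\begin{thebibliography}{WXY}

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BK]{BK} K. Burns and A. Katok, \emph{Manifolds with non-positive curvature}, Ergodic Theory Dynam. Systems 5 (1985), 307--317.

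\bibitem[BM]{BM} K. Burns and V. Matveev, \emph{Open problems and questions about geodesics}, arXiv:1308.5417.

\bibitem[BuK]{BuK} S. Buyalo and V. Kobel'skii, \emph{Generalized graphmanifolds of nonpositive curvature}, St. Petersburg Math. J. 11 (2000), 251--268.

\bibitem[Cr1]{Cr1} C. Croke, \emph{Rigidity for surfaces of non-positive curvature}, Comment. Math. Helv. 65 (1990), 150--169.

\bibitem[Cr2]{Cr2} C. Croke, \emph{Conjugacy rigidity for nonpositively curved graph manifolds}, arXiv:math/0102117.

\bibitem[CEK]{CEK} C. Croke, P. Eberlein and B. Kleiner, \emph{Conjugacy and rigidity for nonpositively curved manifolds of higher rank}, Topology 35 (1996), 273--286.

\bibitem[CFF]{CFF} C. Croke, A. Fathi and J. Feldman, \emph{The marked length-spectrum of a surface of nonpositive curvature}, Topology 31 (1992), 847--855.

\bibitem[CK1]{CK1} C. Croke and B. Kleiner, \emph{Conjugacy and rigidity for manifolds with a parallel vector field}, J. Differential Geom. 39 (1994), 659--680.

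\bibitem[CK2]{CK2} C. Croke and B. Kleiner, \emph{The geodesic flow of a nonpositively curved graph manifold}, Geom. Funct. Anal. 12 (2002), 479--545.

\bibitem[D]{D} J. Dibble, \emph{Totally geodesic maps into manifolds with no focal points}, arXiv:1807.08236.

\bibitem[Eb]{Eb} P. Eberlein, \emph{Euclidean de Rham factor of a lattice of nonpositive curvature}, J. Differential Geom. 18 (1983), 209--220.

\bibitem[Es]{Es} J.-H. Eschenburg, \emph{Horospheres and the stable part of the geodesic flow}, Math. Z. 153 (1977), 237--251.

\bibitem[GL]{GL} C. Guillarmou and T. Lefeuvre, \emph{The marked length spectrum of Anosov manifolds}, Ann. of Math. 190 (2019), 321--344.

\bibitem[GLP]{GLP} C. Guillarmou, T. Lefeuvre and G. Paternain, \emph{Marked length spectrum rigidity for Anosov surfaces}, arXiv:2303.12007.

\bibitem[H]{H} U. Hamenst\"adt, \emph{Cocycles, symplectic structures and intersection}, Geom. Funct. Anal. 9 (1999), 90--140.

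\bibitem[LS]{LS} B. Leeb and P. Scott, \emph{A geometric characteristic splitting in all dimensions}, Comment. Math. Helv. 75 (2000), 201--215.

\bibitem[NW]{NW} T. Nguyen and S. Wang, \emph{Marked length spectrum rigidity for relatively hyperbolic groups}, arXiv:2207.05296.

\bibitem[OS]{OS} J. O'Sullivan, \emph{Riemannian manifolds without focal points}, J. Differential Geom. 11 (1976), 321--333.

\bibitem[O]{O} J.-P. Otal, \emph{Le spectre marqu\'e des longueurs des surfaces \`a courbure n\'egative}, Ann. of Math. 131 (1990), 151--162.

\bibitem[Sch]{Sch} V. Schroeder, \emph{Rigidity of nonpositively curved graphmanifolds}, Math. Ann. 274 (1986), 19--26.

\bibitem[WXY]{WXY} R. Wan, X. Xu and W. Yang, \emph{Marked length spectrum rigidity in groups with contracting elements}, arXiv:2402.10165.

\end{thebibliography}

\end{document}
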